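# Exact boundary controllability of the 3D compressible Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full Euler system of a polytropic gas in an arbitrary smooth bounded domain of $\mathbb R^3$, with a control acting on an open part of the boundary. We prove that the system is exactly controllable, by classical solutions, between neighbourhoods of any two uniform states of rest if and only if this part meets every connected component of the boundary. No condition is imposed on the rays of sound. The control first builds, by a slow motion of the gas, a temperature profile that refracts all sound towards the controlled region.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Main results. 4. Proof of Theorem 3.3. 5. Proof of Theorem 3.4.

## 1 Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary. The density $\rho$, velocity $u$ and pressure $p$ of a polytropic gas in $\Omega$, with exponent $\gamma>1$, satisfy
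$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+(u\cdot\nabla)u)+\nabla p=0,\qquad \partial_tp+u\cdot\nabla p+\gamma p\operatorname{div}u=0. \tag{1.1}
$$
We act on the gas through an open set $\Gamma\subset\partial\Omega$. The rest of the boundary is a wall:
$$
u\cdot n=0\quad\text{on }\partial\Omega\setminus\Gamma. \tag{1.2}
$$
As in [3, 10, 12], nothing is prescribed on $\Gamma$, and the control is the trace of the solution there.

A state $(\rho,u,p)\in H^m(\Omega)$ with $\rho,p>0$ on $\overline\Omega$ is *admissible* if it satisfies the usual compatibility conditions for the closed container: the derivatives $\partial_t^ju$, $0\le j\le m-1$, computed from (1.1), are tangent to $\partial\Omega$. A *uniform state of rest* is a constant triple $(\bar\rho,0,\bar p)$ with $\bar\rho,\bar p>0$.

**Main theorem.** *Let $k\ge4$ and let $\bar V_0,\bar V_1$ be any two uniform states of rest. Suppose that $\Gamma$ meets every connected component of $\partial\Omega$. Then there are $T,\delta>0$ such that, for all admissible $V_0,V_1\in H^{k+2}(\Omega)$ with $\|V_i-\bar V_i\|_{H^{k+2}}<\delta$, problem (1.1), (1.2) has a solution*
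$$
V=(\rho,u,p)\in H^k((0,T)\times\Omega)\subset C^1([0,T]\times\overline\Omega),\qquad \rho,p>0,
$$
*with $V(0)=V_0$ and $V(T)=V_1$. If $\Gamma$ misses a component of $\partial\Omega$, this conclusion is false.*

For classical solutions one can expect neither small time nor large data. The control has no influence on the domain of determinacy of a ball in $\Omega$, and a steep compression wave breaks inside that domain. However, multiplying the speed of sound by $c$ divides $T$ by $c$ and multiplies the allowed velocities by $c$. The theorem is thus the compressible counterpart of the small-time global controllability of incompressible perfect fluids. That property was proved, under the same condition on $\Gamma$, by Coron [3] in 2D and by Glass [10] in 3D.

Earlier exact controllability results for an inviscid gas are one-dimensional. Classical solutions were treated by Li and Rao [14] and by Coron, Glass and Wang [4], and entropy solutions by Glass [11, 12]. On the 3D torus, Nersisyan [18] used the Agrachev–Sarychev method [1] to obtain approximate controllability, and exact controllability in projections, for the isentropic system. His force is finite-dimensional and acts on the whole torus; for the limitations of such forces, see Shirikyan [23]. For viscous compressible fluids in several dimensions, local exact controllability results are due to Ervedoza, Glass and Guerrero [8], Molina [16] and Tao [24]. We know of no earlier result on the exact controllability of (1.1) from a small part of the boundary in dimension greater than one.

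Two obstructions appear in the system linearized at rest. The first is that vorticity and entropy do not move. Coron's return method deals with this by flushing the domain with a potential flow. The second is that sound can be trapped. Its control requires the geometric condition of Bardos, Lebeau and Rauch [2], which already fails when $\Omega$ is a ball and $\Gamma$ is a small cap. We remove this obstruction by changing the speed of sound. The proof has three parts.

1. We construct a steady potential flow and a density profile, constant on its streamlines, for which sound is not trapped. We call such a profile a *lens*. Ours is a honeycomb of thin sheets of cold gas (Section 4.2).
2. We show that the density-dependent incompressible Euler equations can be driven from uniform rest to a lens and back (Section 4.1).
3. We follow this trajectory at low Mach number. Sound is absorbed while the lens is in place, and vorticity and entropy are flushed out afterwards (Section 5).

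Besides the return method, we use several known ideas: the substitution principle of Munk and Prim [17], quasi-static deformation [5], Runge approximation of potential flows [13], Carleman weights [9], multipliers for variable media [25], low Mach number estimates [15, 21], and Russell's passage from stabilization to controllability [20].

The states $V_0,V_1$ may be isentropic, but the trajectory joining them is not. The theorem therefore does not settle the same question for the isentropic system.

**Notation.** We write $\|\cdot\|_m$ for the spatial $H^m$ norm and set
$$
|f|_m=\sum_{j=0}^m\|\partial_t^jf(t)\|_{m-j},\qquad [f]=\int|f|_k\,dt .
$$
Assume that $\Gamma$ meets each component of $\partial\Omega$. In each component choose a closed disc contained in $\Gamma$, and push the boundary slightly outwards over it. This gives a smooth domain $O\supset\Omega$ whose boundary contains a neighbourhood of $\partial\Omega\setminus\Gamma$ in $\partial\Omega$. Put
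$$
M=\overline\Omega,\qquad\omega=\overline O\setminus M .
$$
Then $\omega$ meets every component of $\partial O$. Open sets, interiors and neighbourhoods are understood relative to $\overline O$. A vector field is *tangent* if its normal component vanishes on $\partial O$. We denote by $\mathcal N$ the space of $\varphi\in C^\infty(\overline O)$ with $\partial_n\varphi=0$, and by $\Pi$ the Leray projection in $O$.

## 2 Preliminaries

### 2.1 The Cauchy problem

System (1.1) is invariant under $(\rho,u,p)(t)\mapsto(a\rho,cu,ac^2p)(ct)$. So any uniform state of rest can be normalized to $(1,0,1/\gamma)$. In the variables
$$
q=\frac{(\gamma p)^{1-1/\gamma}-1}{\gamma-1},\qquad\tau=\frac{(\gamma p)^{1/\gamma}}{\rho},\qquad U=(q,u,\tau),
$$
this state is $U_*=(0,0,1)$, and the system becomes
$$
\begin{aligned}
(\partial_t+u\cdot\nabla)q+(1+(\gamma-1)q)\operatorname{div}u&=0,\\
(\partial_t+u\cdot\nabla)u+\tau\nabla q&=0,\\
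(\partial_t+u\cdot\nabla)\tau&=0 .
\end{aligned}\tag{2.1}
$$
We need the small-data form of the classical existence theorem; see [21].

**Theorem 2.1.** *Let $m\ge3$ and let $U_0\in H^m(\Omega)$ be admissible and close to $U_*$. Then (2.1), with $u\cdot n=0$ on all of $\partial\Omega$ and $U(0)=U_0$, has a solution for $|t|\le1$, and $|U-U_*|_m\le C\|U_0-U_*\|_m$.*

We also use a linear existence result [19, 22]. Consider a symmetric hyperbolic system with smooth coefficients, boundary matrix of constant rank and a maximal non-negative boundary condition. If the source is smooth and vanishes in the past, there is a unique smooth solution vanishing in the past.

Finally, for tangent fields and $l\ge1$,
$$
\|v\|_l\le C(\|\operatorname{div}v\|_{l-1}+\|\operatorname{curl}v\|_{l-1}+\|v\|_0). \tag{2.2}
$$

### 2.2 Potential flows

**Lemma 2.2.** *Let $P,P'\subset\overline O$ be disjoint open sets, and let the open set $P_0\subset P$ meet every component of $P$. Let $\varphi\in\mathcal N$ satisfy $\Delta\varphi=0$ outside $P$. Then there are $\varphi_i\in\mathcal N$ with $\operatorname{supp}\Delta\varphi_i\subset P_0$ that converge to $\varphi$, with all derivatives, on compact subsets of $P'$.*

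*Proof.* Let $g\in L^2(P')$ be orthogonal to all $\varphi'\in\mathcal N$ with $\operatorname{supp}\Delta\varphi'\subset P_0$, and extend $g$ by zero. Then $\int g=0$, so we can solve $\Delta z=g$, $\partial_nz=0$. The orthogonality says that $z$ is constant on $P_0$. Being harmonic in $P$, it is constant on $P$. Hence $\int g\varphi=\int z\Delta\varphi=0$. This gives approximation in $L^2(P')$. The differences $\varphi_i-\varphi$ are harmonic in $P'$ and satisfy the Neumann condition, so elliptic regularity completes the proof. ∎

A smooth field $u=\nabla\varphi(t,x)$ is a *flushing flow* on a compact time interval $I$ if it vanishes near the ends of $I$, if $\varphi(t)\in\mathcal N$ and $\Delta\varphi=0$ on $M$, and if every trajectory of $u$ in $\overline O$ visits $\omega$ during $I$. The next lemma goes back to Coron and Glass [3, 10].

**Lemma 2.3.** *Flushing flows exist.*

*Proof.* Let $\mathcal H=\{\varphi\in\mathcal N:\Delta\varphi=0\text{ on }M\}$. Fix $x\in\overline O$ and a vector $e$, tangent to $\partial O$ if $x\in\partial O$. Take $\varphi\in\mathcal N$ with $\nabla\varphi(x)=e$. Subtract an element of $\mathcal N$ whose Laplacian equals $\Delta\varphi$ near $x$ and is small in $L^4$. The result is harmonic near $x$, and its gradient at $x$ is close to $e$. Now apply Lemma 2.2, taking for $P$ the complement of a small closed ball about $x$. We find that $e$ lies in the closure of the vector space $\{\nabla\varphi(x):\varphi\in\mathcal H\}$, and so in that space.

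Join $x$ to $\omega$ by a smooth path, constant near its ends, which lies in $O$ if $x\in O$ and in $\partial O$ otherwise. By a partition of unity in time, it is a trajectory of some $\nabla\varphi(t)$ with $\varphi(t)\in\mathcal H$. Run this flow forwards and then backwards. Every particle returns to its place, and those near $x$ visit $\omega$. By compactness, a concatenation of finitely many such flows is flushing. ∎

### 2.3 A weighted estimate for the Neumann problem

Let $M'$ be a compact neighbourhood of $M$, and let $\theta\in\mathcal N$ have no critical point in $M'$. For $\mu,s\ge1$ put
$$
\Theta=e^{\mu\theta},\qquad\|f\|_{m,s}^2=\sum_{|\alpha|\le m}s^{2(m-|\alpha|)}\|e^{-s\Theta}\partial^\alpha f\|_0^2 . \tag{2.3}
$$

**Lemma 2.4.** *Let $\varrho_\lambda$, $0\le\lambda\le\Lambda$, be a smooth family of smooth positive functions on $\overline O$. There is $\mu$ such that, for every large $s$, there are linear operators $\mathcal V_\lambda$ on vector fields with the following properties. The field $\mathcal V_\lambda b$ is tangent. In $\Omega$ it is divergence free, and $\varrho_\lambda\mathcal V_\lambda b+b$ is a gradient there. For every $m\ge0$, the operator $\mathcal V_\lambda$ on $H^m(O)$ depends smoothly on $\lambda$, and*
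$$
\|\mathcal V_\lambda b\|_{m,s}\le C_m\,s^{1/2}\|b\|_{m,s}, \tag{2.4}
$$
*with $C_m$ independent of $s$ and $\lambda$.*

*Proof.* Let $\tau=1/\varrho_\lambda$ and $\mathcal P=\operatorname{div}(\tau\nabla\cdot)$. Let $\mathcal Z$ be the space of $z\in H^2(O)$ supported in $M'$ with $\partial_nz=0$. We first check the Carleman estimate
$$
s^{3/2}\|e^{s\Theta}z\|_0+s^{1/2}\|e^{s\Theta}\nabla z\|_0\le C\|e^{s\Theta}\mathcal Pz\|_0,\qquad z\in\mathcal Z. \tag{2.5}
$$
Put $w=e^{s\Theta}z$, $X=\tau\nabla\Theta$, $a=\tau|\nabla\Theta|^2$ and $\ell=\frac12\tau\mu^2\Theta|\nabla\theta|^2$. Then
$$
e^{s\Theta}\mathcal Pz=(\mathcal P+s^2a)w-s\mathcal Aw+2s\ell w,\qquad\mathcal Aw=2X\cdot\nabla w+(\operatorname{div}X+2\ell)w .
$$
Since $\partial_nw=0$ and $X$ is tangent, integration by parts produces no boundary terms, and
$$
\begin{aligned}
-\int(\mathcal P+s^2a)w\,\mathcal Aw={}&\int2\tau\nabla X(\nabla w,\nabla w)+(2\ell\tau-X\cdot\nabla\tau)|\nabla w|^2\\
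&+s^2\int(X\cdot\nabla a-2\ell a)w^2+O(\|w\|_0\|\nabla w\|_0).
\end{aligned}
$$
The first integrand is at least $(\tau^2\mu^2|\nabla\theta|^2-C\mu)\Theta|\nabla w|^2$. Also $X\cdot\nabla a-2\ell a\ge(\tau^2\mu^4|\nabla\theta|^4-C\mu^3)\Theta^3$. Fixing $\mu$ large and then taking $s$ large, we obtain (2.5).

By the Lax–Milgram lemma, there is a unique $z\in\mathcal Z$ with
$$
\int e^{2s\Theta}\mathcal Pz\,\mathcal Pz'=\int\tau b\cdot\nabla z'\qquad\text{for all }z'\in\mathcal Z,
$$
and it depends smoothly on $\lambda$. By (2.5), the function $f=-e^{2s\Theta}\mathcal Pz$ satisfies $\|f\|_{0,s}\le Cs^{-1/2}\|b\|_{0,s}$. In the interior of $M'$ it solves, in the sense of transposition,
$$
\operatorname{div}(\tau(\nabla f-b))=0,\qquad(\nabla f-b)\cdot n=0\ \text{ on }\partial O .
$$
Let $\chi$ be a cut-off equal to $1$ near $M$ and supported in the interior of $M'$. Local elliptic estimates for $e^{-s\Theta}f$, in which each derivative of the weight costs a factor $s$, give
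$$
\|\chi\nabla f\|_{m,s}\le C_m(s^{m+1}\|f\|_{0,s}+\|b\|_{m,s}).
$$
So $\mathcal V_\lambda b=\chi\tau(\nabla f-b)$ satisfies (2.4). Smoothness in $\lambda$ follows by differentiating the equation for $f$ and using the same estimates. ∎

## 3 Main results

### 3.1 Exact controllability of the Euler system

**Theorem 3.1.** *Let $k\ge4$ and let $\Gamma$ meet every component of $\partial\Omega$. There are $T,\delta>0$ such that any two admissible states $U_0,U_1\in H^{k+2}(\Omega)$ with $\|U_i-U_*\|_{k+2}<\delta$ are joined by a solution $U\in H^k((0,T)\times\Omega)$ of (2.1), (1.2) with positive density and pressure. If $U_0$ or $U_1$ is a uniform state of rest, the continuation of $U$ by that state is locally of class $H^k$.*

*Proof of the Main theorem.* By scaling, Theorem 3.1 holds near every uniform state of rest. These states are admissible and form a connected set. So finitely many applications of the theorem join $\bar V_0$ to $\bar V_1$. Two more join $V_0$ to $\bar V_0$ and $\bar V_1$ to $V_1$.

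If $\Gamma$ misses a component of $\partial\Omega$, that component is invariant under the flow of $u$. The range of $p\rho^{-\gamma}$ on it is then independent of time. Hence $\bar V_0$ cannot be joined to a uniform state with a different entropy, and there are such states arbitrarily close to $\bar V_1$. ∎

### 3.2 Proof of Theorem 3.1

**Definition 3.2.** A positive function $\varrho\in C^1(\overline O)$ is a *lens* if there is a smooth tangent field $X$ such that
$$
\nabla X(\xi,\xi)+\tfrac12(X\cdot\nabla\log\varrho)|\xi|^2>0\qquad\text{on }M\text{ for all }\xi\in\mathbb R^3\setminus\{0\}. \tag{3.1}
$$

This says that the flow of $X$ expands the acoustic metric $\varrho\,dx^2$ on $M$. Lenses form an open subset of $C^1$.

Theorem 3.1 follows from two results, proved in Sections 4 and 5. The first concerns the density-dependent incompressible Euler equations
$$
\partial_t\varrho+u\cdot\nabla\varrho=0,\qquad\varrho(\partial_tu+(u\cdot\nabla)u)+\nabla p=0,\qquad\operatorname{div}u=0. \tag{3.2}
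$$

**Theorem 3.3.** *For every $m$ there are $T_*>0$ and $(\varrho^0,u^0,p^0)\in C^m(\mathbb R\times\overline O)$, with $\varrho^0>0$ and $u^0$ tangent, such that:*

*(i) system (3.2) holds in $\mathbb R\times\Omega$, and $(\varrho^0-1,u^0,p^0)$ is supported in $(0,T_*)\times\overline O$;*

*(ii) $\varrho^0(t_*)$ is a lens for some $t_*\in(0,T_*)$;*

*(iii) on some intervals $I_-\subset(0,t_*)$ and $I_+\subset(t_*,T_*)$, we have $\varrho^0=1$ and $u^0$ is a flushing flow.*

Fix such a trajectory with $m$ much larger than $k$. Choose $\psi^0$, compactly supported in time in $(0,T_*)$, with $\partial_n\psi^0=0$ on $\partial O$ and
$$
\Delta\psi^0=-(\partial_t+u^0\cdot\nabla)p^0\quad\text{in }\Omega .
$$
This is possible because the mean of the right-hand side can be compensated in $\omega$. For small $\varepsilon>0$ put $T=T_*/\varepsilon$ and
$$
(\bar q,\bar u,\bar\tau)(t,x)=\big(\varepsilon^2p^0,\ \varepsilon u^0+\varepsilon^3\nabla\psi^0,\ 1/\varrho^0\big)(\varepsilon t,x). \tag{3.3}
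$$
In this formula we replace $\varrho^0,u^0,p^0,\psi^0$ by smooth functions that are $\varepsilon^3$-close to them in $C^{k+3}$. We keep the boundary conditions, the support conditions, and the values of $\varrho^0,u^0$ on $I_\pm$.

Substitute (3.3) into (2.1), multiply the third equation by $\varepsilon$, and denote the residual by $-F^0$. By (3.2) and the choice of $\psi^0$, we have $|F^0|_k\le C\varepsilon^4$ in $\Omega$. Thus, with norms taken over $\Omega$,
$$
[F^0]\le C\varepsilon^3. \tag{3.4}
$$

For $W=(q,v,\sigma)$ consider the linear operator
$$
LW=\begin{pmatrix}Dq+\tilde c\operatorname{div}v+v\cdot\nabla\bar q+(\gamma-1)q\operatorname{div}\bar u\\ Dv+\tilde\tau H\nabla q+(v\cdot\nabla)\bar u+\varepsilon^{-1}\sigma\nabla\bar q\\ D\sigma+\varepsilon v\cdot\nabla\bar\tau\end{pmatrix},\qquad D=\partial_t+\tilde u\cdot\nabla . \tag{3.5}
$$
We assume that $\tilde u$ is tangent, that $H$ is a symmetric matrix equal to $I$ for $1\le t\le T-1$, and that on $[0,T]\times O$
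$$
|\tilde u-\bar u|_k+|\tilde c-1|_k+|\tilde\tau-\bar\tau|_k+|H-I|_{k+1}\le\varepsilon^{3/2}. \tag{3.6}
$$
Let $\mathcal X$ be the space of functions $W$ on $\mathbb R\times O$ that vanish for $t\notin[0,T]$, have tangent $v$, and satisfy $\|W\|_{\mathcal X}=\operatorname{ess\,sup}_t|W|_k<\infty$.

**Theorem 3.4.** *There are $C,\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$ and all coefficients as above. If $F\in H^k(\mathbb R\times O)$ vanishes for $t\notin[0,T]$, there is $W\in\mathcal X$ with $LW=F$ in $(0,T)\times\Omega$ and $\|W\|_{\mathcal X}\le C[F]$.*

We now deduce Theorem 3.1.

**Step 1.** The velocities of $U_0$ and $U_1$ need not have tangent extensions to $O$. For this reason we use Lagrangian coordinates near $t=0$ and $t=T$.

Let $(q^\sharp,u^\sharp,\tau^\sharp)$ be the solution issued from $U_0$ given by Theorem 2.1, and let $\phi_t:M\to M$ be the flow of $u^\sharp$. Take a cut-off $\vartheta(t)\in[0,1]$ equal to $1$ near $0$ and to $0$ for $t\ge1/2$. For $t\le T/2$ set
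$$
\Xi_t=\phi_{t\vartheta(t)},\qquad(q^\flat,\tau^\flat)(t,x)=\vartheta(t)\,(q^\sharp,\tau^\sharp-1)(t,\Xi_t(x)).
$$
For $t\ge T/2$ do the same with the backward solution equal to $U_1$ at time $T$. The standard estimates for flows and compositions in Sobolev spaces give
$$
|\Xi-\mathrm{id}|_{k+2}+|(q^\flat,\tau^\flat)|_{k+1}\le C\delta .
$$
Define new unknowns by $\hat q=q\circ\Xi$, $\hat\tau=\tau\circ\Xi$ and $u\circ\Xi=\partial_t\Xi+(\nabla\Xi)\hat u$. With $\hat D=\partial_t+\hat u\cdot\nabla$ and $H=(\nabla\Xi^{\top}\nabla\Xi)^{-1}$, system (2.1) reads
$$
\begin{aligned}
\hat D\hat q+(1+(\gamma-1)\hat q)(\operatorname{div}\hat u+\hat D\log\det\nabla\Xi)&=0,\\
\hat D\hat u+\hat\tau H\nabla\hat q+(\nabla\Xi)^{-1}\big(\partial_t^2\Xi+2(\hat u\cdot\nabla)\partial_t\Xi+\nabla^2\Xi(\hat u,\hat u)\big)&=0,\\
\hat D\hat\tau&=0 .
\end{aligned}\tag{3.7}
$$
The map $\Xi_t$ preserves $\partial\Omega$ and is close to the identity. So (1.2) holds whenever $\hat u$ is tangent to $\partial O$. We extend $q^\flat$, $\tau^\flat$ and $H-I$ to $O$ by a fixed linear extension operator.

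**Step 2.** We look for a solution of (3.7) in the form
$$
(\hat q,\hat u,\hat\tau)=(\bar q+q^\flat+q,\ \bar u+v,\ \bar\tau+\tau^\flat+\varepsilon^{-1}\sigma),\qquad W=(q,v,\sigma)\in\mathcal X .
$$
Every such function corresponds to a path from $U_0$ to $U_1$. Let $L_W$ be the operator (3.5) with $\tilde u=\hat u$, $\tilde c=1+(\gamma-1)\hat q$ and $\tilde\tau=\hat\tau$. After multiplication of its last equation by $\varepsilon$, system (3.7) becomes
$$
L_WW=F^0+F^\flat(W)\quad\text{in }(0,T)\times\Omega . \tag{3.8}
$$
Here $F^\flat(W)$ is a polynomial in the components of $W$ and involves no derivative of $W$. Its coefficients are at most $C_\varepsilon\delta$ in the norm $|\cdot|_k$.

Near $t=0$ and $t=T$ we have $F^\flat(0)=0$, since $(q^\flat,0,1+\tau^\flat)$ solves (3.7) there. So for $W\in\mathcal X$ the right-hand side of (3.8), continued by zero in time, belongs to $H^k(\mathbb R\times\Omega)$. Let $F(W)$ be its extension to $O$. By (3.4), if $\delta\le\delta(\varepsilon)$ and $\|W\|_{\mathcal X}\le1$, then $[F(W)]\le C_1\varepsilon^3$, with $C_1$ independent of $\varepsilon$.

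Let $\mathcal K$ be the closed ball of radius $CC_1\varepsilon^3$ in $\mathcal X$, where $C$ is the constant of Theorem 3.4. It is convex and compact in $L^2$. Fix $\varepsilon$ small and then $\delta$ small, so that the coefficients of $L_W$ satisfy (3.6) for all $W\in\mathcal K$. By Theorem 3.4, the convex sets
$$
\{W'\in\mathcal K:\ L_WW'=F(W)\text{ in }(0,T)\times\Omega\},\qquad W\in\mathcal K,
$$
are non-empty. Convergence in $\mathcal K$ implies convergence in $H^{k-1}(\mathbb R\times O)$, so this set-valued map has a closed graph. The Kakutani–Fan theorem gives a fixed point, which solves (3.8).

The corresponding solution $U$ is of class $H^k$, and its density and pressure are positive by (3.6). If $U_0$ is a uniform state of rest, then near $t=0$ we have $\Xi=\mathrm{id}$ and $U=U_0+(q,v,\varepsilon^{-1}\sigma)$ with $W\in\mathcal X$. The same holds for $U_1$. This proves the last assertion of Theorem 3.1. ∎

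## 4 Proof of Theorem 3.3

### 4.1 Reduction to a steady flow

Fix $G\in C^\infty(\mathbb R)$ with $G'<0$ on $(-\infty,2)$ and $G=0$ on $[2,\infty)$. The following proposition is proved in Section 4.2.

**Proposition 4.1.** *There are a compact neighbourhood $M'$ of $M$, functions $\theta,\varphi\in\mathcal N$ and $\Phi\in C^\infty(\overline O)$, and a number $\Lambda>0$ such that:*

*(i) $\nabla\theta\ne0$ and $\Delta\varphi=0$ on $M'$;*

*(ii) $\nabla\varphi\cdot\nabla\Phi=0$ and $\nabla\varphi\cdot\nabla\theta>0$ on $M'\cap\{\Phi\le6\}$;*

*(iii) $\exp(2\Lambda G(\Phi))$ is a lens.*

*Proof of Theorem 3.3.* **Step 1.** We use Clebsch variables. Write $D_u=\partial_t+u\cdot\nabla$, and suppose that in $\Omega$
$$
D_u\varrho=0,\qquad\big(D_u\alpha-\tfrac12|u|^2\big)\nabla\varrho=0,\qquad\varrho u+\alpha\nabla\varrho=\nabla f,\qquad\operatorname{div}u=0 \tag{4.1}
$$
for some functions $\alpha$ and $f$. Apply to the third equation the operator $\partial_t+\mathcal L_u$, where $\mathcal L_u$ is the Lie derivative on one-forms. We get $\varrho D_uu+\nabla(\frac12\varrho|u|^2-D_uf)=0$. So (4.1) implies (3.2).

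For $0\le\lambda\le\Lambda$ put
$$
\varrho_\lambda=e^{2\lambda G(\Phi)},\qquad u_\lambda=\varrho_\lambda^{-1/2}\nabla\varphi,\qquad\alpha_\lambda=\tfrac12\varrho_\lambda^{-1/2}\varphi .
$$
Since $\nabla\varphi\cdot\nabla\varrho_\lambda=0$ on $M$, these are steady solutions of (4.1), with $f=\varrho_\lambda^{1/2}\varphi$. They are Munk–Prim transforms of $\nabla\varphi$.

We shall move slowly along this family. Take $\lambda_1\in C_c^\infty(0,1)$ with values in $[0,\Lambda]$ and $\lambda_1(1/2)=\Lambda$. From now on $\lambda=\lambda_1(\kappa t)$, with $\kappa$ small.

Fix $m\ge4$. In the rest of this proof, $\|\cdot\|$ is the norm (2.3) taken over $\mathbb R\times O$, with derivatives in both $t$ and $x$. For fixed $s$ it is equivalent to the norm of $H^m(\mathbb R\times O)$. Let $\mathcal B$ be the set of tangent fields $v$ that vanish for $t\le0$ and satisfy $\|v\|\le\delta_0$. We choose first $s$ large, then $\delta_0$ small, then $\kappa$ small. Constants denoted by $C$ are independent of these three parameters.

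**Step 2.** For $v\in\mathcal B$ and $u=u_\lambda+v$, we construct a right inverse of $D_u$ on $M_4=M\cap\{\Phi\le4\}$.

Consider the streamline of a steady field $u_{\lambda'}$ issued from $x\in M_4$. While it stays in $M'$, the function $\Phi$ is constant along it and $\theta$ increases at a rate bounded from below. So it reaches $\omega$ in bounded time, before leaving the interior of $M'$.

By compactness there are $r_0,T_0>0$ with the following property, for small $\delta_0$ and $\kappa$. To each $(t_i,x_i)\in\mathbb R\times M_4$ there corresponds $t_i'\in[t_i+r_0,t_i+T_0]$, independent of $v$, such that every trajectory of $u$ issued from the ball of radius $r_0$ about $(t_i,x_i)$

- stays in $M'\cap\{|\Phi-\Phi(x_i)|<1/2\}$ until time $t_i'+r_0$;
- lies in $\omega$ for $t_i'\le t\le t_i'+r_0$.

Choose functions $\zeta_i$ supported in such balls, with bounded overlap and uniformly bounded derivatives, whose sum is $1$ on $\mathbb R\times M_4$. Given $g$, let $g_i$ solve $D_ug_i=\zeta_ig$ and vanish in the past. Let $\vartheta_i(t)$ be translates of one cut-off, passing from $1$ to $0$ on $[t_i',t_i'+r_0]$. Set $S_vg=\sum\vartheta_ig_i$. Then
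$$
D_uS_vg=\Big(\sum\zeta_i\Big)g\quad\text{on }\mathbb R\times M. \tag{4.2}
$$
If $g$ is supported in $\{\Phi\le2\}$, then $S_vg$ is supported in $\{\Phi\le3\}$. If $g$ vanishes for $t\le0$, or for all large $t$, so does $S_vg$.

We claim that
$$
\|S_vg\|\le Cs^{-1}\|g\|. \tag{4.3}
$$
Up to time $t_i'+r_0$ we have $u\cdot\nabla\Theta\ge c>0$ on the support of $g_i$. Apply $\partial^\alpha_{t,x}$, $|\alpha|\le m$, to the equation for $g_i$. Multiply by $e^{-2s\Theta}\partial^\alpha g_i$ and integrate up to that time. This gives
$$
(cs-C)\|e^{-s\Theta}\partial^\alpha g_i\|_{L^2}\le\|e^{-s\Theta}\partial^\alpha(\zeta_ig)\|_{L^2}+\|e^{-s\Theta}[\partial^\alpha,u\cdot\nabla]g_i\|_{L^2}.
$$
Multiply by $s^{m-|\alpha|}$ and sum over $\alpha$. The commutators contribute at most $C+C_s\delta_0$ times the weighted norm of $g_i$, and are absorbed. Summing the squares over $i$ proves (4.3).

**Step 3.** For $v\in\mathcal B$ define
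$$
\begin{aligned}
r&=S_v\big(-\partial_t\varrho_\lambda-v\cdot\nabla\varrho_\lambda\big),\\
a&=S_v\big(-\partial_t\alpha_\lambda-v\cdot\nabla\alpha_\lambda+u_\lambda\cdot v+\tfrac12|v|^2\big),\\
\mathcal Tv&=\mathcal V_\lambda\big(r(u_\lambda-\nabla\alpha_\lambda)+a\nabla\varrho_\lambda+rv+\Pi(a\nabla r)\big).
\end{aligned}
$$
The map $(a,r)\mapsto\Pi(a\nabla r)$ is bounded and bilinear on $H^m(\mathbb R\times O)$. For derivatives other than $\partial_t^m$, this follows from (2.2) and $\operatorname{curl}(a\nabla r)=\nabla a\times\nabla r$. For $\partial_t^m$ we use $\Pi(a\nabla\partial_t^mr)=-\Pi(\partial_t^mr\,\nabla a)$.

The functions $\partial_t\varrho_\lambda$ and $\partial_t\alpha_\lambda$ are of size $\kappa$ on a time interval of length $1/\kappa$. Time derivatives of $\mathcal V_\lambda$ have norm at most $C_s\kappa$. Hence (4.3) and (2.4) give
$$
\|r\|+\|a\|\le Cs^{-1}\delta_0+C_s(\delta_0^2+\kappa^{1/2}),\qquad\|\mathcal Tv\|\le Cs^{-1/2}\delta_0+C_s(\delta_0^2+\kappa^{1/2}).
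$$
With our order of choices, $\mathcal T$ maps $\mathcal B$ into itself. Weak convergence in $\mathcal B$ implies local convergence in $C^1$, which allows us to pass to the limit in the transport equations and in the products. So $\mathcal T$ is weakly continuous, and it has a fixed point $v$ by the Schauder–Tychonoff theorem.

**Step 4.** Put $\varrho=\varrho_\lambda+r$, $\alpha=\alpha_\lambda+a$ and $u=u_\lambda+v$. The source in the definition of $r$ is supported in $\{\Phi\le2\}$. So (4.2) gives $D_u\varrho=0$ on all of $M$, and $\nabla\varrho$ is supported in $\{\Phi\le3\}$. It also gives $D_u\alpha=\frac12|u|^2$ on $M_4$. Modulo gradients,
$$
\varrho u+\alpha\nabla\varrho\equiv\varrho_\lambda v+r(u_\lambda-\nabla\alpha_\lambda)+a\nabla\varrho_\lambda+rv+\Pi(a\nabla r).
$$
By Lemma 2.4, the right-hand side is a gradient in $\Omega$, and $\operatorname{div}u=0$ there. Thus (4.1) holds.

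Since $r$ is as small as we wish in $C^1$, the density is positive and is a lens at time $1/(2\kappa)$. When $\lambda=0$ we have $\nabla\varrho_\lambda=0$. Therefore $r=0$ for $t\le0$ and for all large $t$, and at these times $v=\mathcal Tv=0$. So $(\varrho,u)=(1,\nabla\varphi)$ outside a bounded time interval.

Any gradient of a time-dependent harmonic function solves (3.2) with $\varrho=1$. We can therefore switch $\nabla\varphi$ off at both ends by a scalar factor, and add on each side a flushing flow from Lemma 2.3. Finally, normalize the pressure to have zero mean in $\Omega$, extend it linearly to $O$, and shift the time. Since $m$ is arbitrary, Theorem 3.3 follows by Sobolev embedding. ∎

### 4.2 Proof of Proposition 4.1

We cut the domain into thin tubes and construct a flow along their walls. The cold gas will lie near these walls.

**Step 1. Coordinates.** Remove one point of $\omega$ from each component of $\partial O$, and call the remaining surface $S$. We claim that there is an immersion
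$$
y=(y_1,y_2,y_3):O\cup S\to\mathbb R^3\qquad\text{with }y_1=0\text{ on }S .
$$
We use the relative Hirsch–Gromov theorem [7, Section 7.2]. Let $N$ be an $n$-manifold, and let $B\subset N$ be a closed set such that each component of $N\setminus B$ contains a proper ray of $N$. The theorem states that a trivialization $TN\to\mathbb R^n$ which is the differential of a map near $B$ is homotopic to the differential of an immersion that agrees with this map near $B$.

Each component of $S$ has the homotopy type of a graph, so the normal $n:S\to\mathbb S^2$ is null-homotopic. Lifting the homotopy, we get a null-homotopic map $R:S\to SO(3)$ with $Rn=e_1$. The theorem with $B=\emptyset$ gives an immersion $(y_2,y_3):S\to\mathbb R^2$ whose differential is homotopic to $R|_{TS}$. Together with the signed distance $y_1$, it defines an immersion of a two-sided collar of $S$ whose Jacobian matrix is null-homotopic in $GL(3)$.

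Let $B$ be the union of $S$ and the outer half of the collar, and let $N=O\cup B$. The Jacobian matrix extends from a neighbourhood of $B$ to a map $N\to GL(3)$. The set $N\setminus B=O$ contains a proper ray, which ends at a removed point. A second application of the theorem proves the claim.

Fix a finite decreasing chain of compact neighbourhoods of $M$ in $O\cup S$, each contained in the interior of the preceding one. We denote the current one by $M'$, and pass to the next whenever a construction needs a margin.

Replacing $y_2$ by $y_1+cy_2$ with small $c>0$, we may assume that the angle $\beta(x)$ between $\nabla y_1$ and $\nabla y_2$ satisfies
$$
0<\beta<\pi/20\quad\text{on }M'. \tag{4.4}
$$
Let $\partial_1,\partial_2,\partial_3$ be the coordinate vector fields of $y$. For $h>0$ small compared with the margins, set
$$
\Sigma=\sin(\pi y_1/h)\sin(\pi y_2/h),\qquad K=\{\Sigma=0\}.
$$
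We call the surfaces $\{y_i\in h\mathbb Z\}$, $i=1,2$, *faces*, and their curves of intersection *edges*. Note that $S\subset K$.

Off $K$, let $c_i$ be the midpoint of the interval of $\mathbb R\setminus h\mathbb Z$ containing $y_i$, and put
$$
Y=e^{\nu y_3}\Big(\partial_3+\nu\sum_{i=1}^2(y_i-c_i)\partial_i\Big).
$$
Then $\nabla Y=e^{\nu y_3}(\nu I+\nabla\partial_3+O(\nu^2h))$. We fix $\nu$ large and then $h$ small, so that
$$
\nabla Y(\xi,\xi)>0\quad\text{on }M'\setminus K\text{ for }\xi\ne0. \tag{4.5}
$$

**Step 2. A flow along the faces.** We construct $\theta\in\mathcal N$ such that, on $M'$:

(a) $\partial_3\theta>0$, and $\nabla\theta$ is tangent to the faces;

(b) $\Delta\theta$ is a smooth multiple of $\Sigma^8$;

(c) along the edges, $\nabla^2\theta$ is positive definite on the normal planes.

Near an edge, translate $y'=(y_1,y_2)$ so that the edge is $\{y'=0\}$. We look for
$$
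\theta=F(y_3)+\sum_{l=1}^{20}P_l(y',y_3),
$$
where $P_l$ is a homogeneous polynomial of degree $l$ in $y'$.

The lowest-order contributions of $P_l$ to $\Delta\theta$ and to the normal derivatives on the two faces are computed in the Euclidean plane normal to the edge. They are the planar Laplacian of $P_l$ and its normal derivatives on two lines meeting at the angle $\beta$. This defines a linear map between spaces of dimension $l+1$. It is injective, because a non-zero homogeneous harmonic polynomial of degree $l$ can satisfy both Neumann conditions only if $\sin l\beta=0$, which (4.4) excludes. So $P_1,\dots,P_{20}$ are determined successively, and smoothly in $y_3$, by the conditions
$$
\Delta\theta=O(|y'|^{19}),\qquad\nabla y_i\cdot\nabla\theta=O(|y'|^{20})\ \text{ on }\{y_i=0\},\quad i=1,2. \tag{4.6}
$$

At a point of the edge, $\nabla^2\theta$ is a linear function of $(F',F'')$ with coefficients independent of $F$. To compute the coefficient of $F''$, suppose that $F'=0$ at this point. Then $\nabla\theta=0$ there. Differentiating the second relation in (4.6) along the faces shows that $\nabla y_1$ and $\nabla y_2$ are eigenvectors of $\nabla^2\theta$. They are not orthogonal, so $\nabla^2\theta$ is scalar on the normal plane. As $\Delta\theta=0$ on the edge, this scalar is $-\frac12F''|\partial_3|^{-2}$. Hence (c) holds for $F(y_3)=-e^{-\nu_1y_3}$ with $\nu_1$ large.

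We now multiply $\sum P_l$ by a cut-off in $y'$ equal to $1$ near the edge, and do this for every edge. This defines $\theta$ on $M'$.

Next we correct $\theta$ on each face $\{y_1=jh\}$ by adding
$$
\sum_{l=1}^9b_l(y_2,y_3)(y_1-jh)^l,
$$
multiplied by a cut-off in $y_1$. The coefficient $b_1$ cancels the normal derivative. Then $b_2,\dots,b_9$ cancel, in turn, the Taylor coefficients of $\Delta\theta$ of orders $0,\dots,7$ in $y_1-jh$. By (4.6) and induction, $b_l$ vanishes to order $21-l\ge12$ at the edges. So the correction vanishes to order $12$ on the faces of the other family. We treat those faces in the same way, and the two corrections do not disturb each other or property (c).

All the cut-offs are independent of $y_3$. If they are narrow enough, then $\partial_3\theta>0$ and $|F^{-1}(\theta)-y_3|<h$. Thus (a)–(c) hold. Since $S\subset K$, we can extend $\theta$ from $M'$ to an element of $\mathcal N$.

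Along the edges, $\nabla\theta$ is non-zero and parallel to the edge. By (c), there are $\nu_2>0$ and an open neighbourhood $\mathcal U$ of the edges such that
$$
\nabla^2\theta+\nu_2\nabla\theta\otimes\nabla\theta\ \text{ is positive definite on }\overline{\mathcal U}\cap M'. \tag{4.7}
$$

**Step 3. Two first integrals.** We need a simple fact; compare [6, Section 6.4]. If a smooth tangent field $v$ is $C^2$-close to $\nabla\theta$, then for every smooth $g$ there is a smooth $f$ with
$$
v\cdot\nabla f=g\ \text{ on }M'',\qquad\|f\|_{C^1}\le C\|g\|_{C^1}, \tag{4.8}
$$
where $M''$ is the next neighbourhood in the chain. Indeed, let $x_t$ be the backward orbit of $x$. It leaves $M'$ in bounded time, because $v\cdot\nabla\theta>0$ there. Let $\chi\ge0$ vanish near $M''$ and equal $1$ outside a compact subset of the interior of $M'$. Let $b$ be a smooth function with $b(0)=1$ and sufficiently small support. Near $M''$ we can take
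$$
f(x)=\int_0^\infty g(x_t)\,b\Big(\int_0^t\chi(x_{t'})\,dt'\Big)dt .
$$

By (a), $\nabla\theta\cdot\nabla\Sigma$ is a smooth multiple of $\Sigma$. So (4.8) gives a first integral of $\nabla\theta$ of the form $\Psi=e^{f_0}\Sigma$, with $f_0$ smooth.

We construct a second first integral $\psi$ near $K$. Use the local coordinates $(y_1,y_2,F^{-1}(\theta))$, and consider the closed cubes of the lattice $h\mathbb Z^3$ that meet $M''$. Their sides contained in $K$, stacked in the third direction, form finitely many maximal rectangles, which cover $K\cap M''$. Each rectangle is bounded by two edges and by two level curves of $\theta$, and these level curves miss $M''$. By (a), the streamlines of $\nabla\theta$ cross the rectangle from bottom to top.

On the bottom side choose a smooth function with values in $[0,1]$ that vanishes near both ends. We require all its critical points to be so close to the ends that their streamlines in the rectangle stay in $\mathcal U$. Such a function rises steeply near one end and then decreases across the side. Extend it to the nearby part of the level surface of $\theta$, and then along the streamlines.

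These functions vanish near the edges, so they fit together. After extension and passing to the next neighbourhood, we obtain a smooth function $\psi$, with $0\le\psi\le1$, such that
$$
\nabla\theta\cdot\nabla\psi=0\ \text{ near }K\cap M',\qquad d\Psi\wedge d\psi\ne0\ \text{ on }(K\cap M')\setminus\mathcal U. \tag{4.9}
$$

**Step 4. The harmonic potential.** Everything constructed so far is now fixed. Let $\eta>0$ be small. By (b), cutting off $\Delta\theta$ at the scale $|\Sigma|\sim\eta^{1/2}$ gives a function of size $O(\eta^3)$ in $C^2$. Correct its mean outside $M'$ and solve the Neumann problem. We get $\theta'\in\mathcal N$ with
$$
\|\theta'-\theta\|_{C^3}\le C\eta^3,\qquad\Delta\theta'=0\ \text{ on }K_\eta=M'\cap\{|\Sigma|\le\eta^{1/2}\}.
$$
Every component of $\overline O\setminus K_\eta$ meets $\overline O\setminus M'$. Indeed, $\Sigma$ is constant along the integral curves of $\partial_3$, and these curves leave $M'$.

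By Lemma 2.2, there is $\varphi\in\mathcal N$, harmonic on $M'$, which approximates $\theta'$ as well as we wish on compact subsets of the interior of $K_\eta$. Pass to the next neighbourhood, and glue $\nabla\varphi$ to $\nabla\theta'$ by a cut-off. This gives a smooth tangent field $v$ with
$$
\|v-\nabla\theta\|_{C^2}\le C\eta^3,\qquad v=\nabla\varphi\ \text{ near }M'\cap\{|\Sigma|\le\tfrac12\eta^{1/2}\}. \tag{4.10}
$$
Using (4.8), solve $v\cdot\nabla f=-(v-\nabla\theta)\cdot\nabla(\eta^{-2}\Psi^2+\psi)$. Then $\|f\|_{C^1}\le C\eta$. Set
$$
\Phi=\eta^{-2}\Psi^2+\psi+f
$$
on the last neighbourhood $M'$, and extend $\Phi$ smoothly to $\overline O$. On $M'\cap\{\Phi\le6\}$ we have $|\Sigma|\le C\eta$. So (i) and (ii) hold for small $\eta$, by (4.9) and (4.10).

**Step 5. The lens.** Let $Q(x)$ be a smooth symmetric matrix that is positive definite in $O$ and equals the projection onto the tangent plane on $\partial O$. Consider the compact sets
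$$
Z_1=M\cap\{\Phi\le2,\ Q\nabla\Phi=0\},\qquad Z_2=M\cap\{\Phi\ge2\}.
$$

On $(M\cap\{\Phi\le2\})\setminus\mathcal U$ we have $d\Psi\wedge d\Phi=d\Psi\wedge d\psi+O(\eta)\ne0$, by (4.9). Since $\Psi=0$ on $\partial O\cap M'$, this implies $Q\nabla\Phi\ne0$, at boundary points as well. Thus $Z_1\subset\mathcal U$. By (4.7) and (4.10), the Hessian of $e^{\nu_2\varphi}$ is positive definite on $Z_1$.

On $K\cap M$ we have $\Phi\le1+C\eta$, so $Z_2\cap K=\emptyset$. Off $K$,
$$
Y\cdot\nabla\Phi=2\eta^{-2}\Psi^2\Big(Y\cdot\nabla f_0+\frac{\pi\nu}{h}e^{\nu y_3}\sum_{i=1}^2(y_i-c_i)\cot\frac{\pi y_i}{h}\Big)+O(1).
$$
Each term of the sum is non-positive and tends to $-\infty$ as $y_i$ approaches $h\mathbb Z$. On $M\cap\{\Phi=2\}$ we have $\eta^{-2}\Psi^2\ge1/2$ and $|\Sigma|\le C\eta$. Hence $Y\cdot\nabla\Phi<0$ on this set for small $\eta$. In particular $Z_1\cap Z_2=\emptyset$. We now fix $\eta$.

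Choose cut-offs $\zeta_1,\zeta_2\ge0$ with disjoint supports and with $\zeta_i=1$ near $Z_i$. Take the support of $\zeta_2$ in the interior of $M'$, disjoint from $K$, and so close to $Z_2$ that $\zeta_2Y\cdot\nabla\Phi\le0$ on $M\cap\{\Phi\le2\}$. The field
$$
X=\zeta_1\nabla e^{\nu_2\varphi}+\zeta_2Y-\kappa_1Q\nabla\Phi
$$
is smooth and tangent. For small $\kappa_1>0$, the form $\nabla X(\xi,\xi)$ is positive definite near $Z_1\cup Z_2$, by (4.5) and the property of $Z_1$ above. By (ii),
$$
X\cdot\nabla\Phi\le-\kappa_1Q\nabla\Phi\cdot\nabla\Phi\quad\text{on }M\cap\{\Phi\le2\}.
$$
For $\varrho=\exp(2\Lambda G(\Phi))$ we have $\frac12X\cdot\nabla\log\varrho=\Lambda G'(\Phi)\,X\cdot\nabla\Phi$. The coefficient of $\Lambda$ is non-negative on $M$ and positive on $M\setminus(Z_1\cup Z_2)$. By compactness, (3.1) holds for large $\Lambda$. ∎

## 5 Proof of Theorem 3.4

### 5.1 Reduction to a stabilization property

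It suffices to treat smooth coefficients and smooth sources supported in $(0,T)\times\overline O$. Indeed, the proof below is unaffected by a constant factor in (3.6), and it uses $H=I$ only for $2\le t\le T-2$. So the general case follows by smoothing and weak-$*$ compactness in $\mathcal X$.

The operator $L$ is symmetrized by $\operatorname{diag}(\tilde c^{-1},(\tilde\tau H)^{-1},1)$. Its boundary matrix has rank two, and the condition $v\cdot n=0$ is maximal non-negative. Hence all the solutions considered below exist and are smooth.

**Proposition 5.1.** *There is $C$ such that the following holds for every $\eta\in(0,1)$ and $\varepsilon\le\varepsilon(\eta)$. If $F$ is smooth and supported in $(0,1)\times\overline O$, there is a smooth $W$ on $[0,T]\times\overline O$, vanishing near $t=0$ and with tangent $v$, such that $LW=F$ in $(0,T)\times\Omega$ and*
$$
|W|_k\le C[F]\ \text{ on }[0,T],\qquad|W|_k\le C\eta[F]\ \text{ on }[T-1,T].
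$$

*Proof of Theorem 3.4.* Multiply this $W$ by a cut-off $\vartheta(t)$ passing from $1$ to $0$ inside $(T-1,T)$. Then $\vartheta W\in\mathcal X$, and $F-L(\vartheta W)=-\vartheta'W$ in $\Omega$. This remainder is supported in $(T-1,T)$. For a suitable fixed $\eta$ it satisfies $[\vartheta'W]\le\frac12[F]$.

Our assumptions are invariant under $t\mapsto T-t$ combined with a change of sign of all velocities. So the same construction turns a source supported in $(T-1,T)$ into a remainder supported in $(0,1)$, of at most half its size. Alternating the two constructions gives a series that converges geometrically in $\mathcal X$. This proves the theorem for sources supported in either interval.

For general $F$, let $W$ be the solution of $LW=F$ in $O$ that vanishes near $t=0$. By Lemma 5.2 below and the inequality $|F|_{k-1}\le[F]$, we have $|W|_k\le C[F]$. The remainder $F-L(\vartheta W)$ is supported in $(T-1,T)$ and has size at most $C[F]$. So the preceding case applies. ∎

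### 5.2 Energy estimates

Let $LW=F=(F_1,F_2,F_3)$ in $O$ on a subinterval of $[0,T]$, with $v$ tangent. Following [15, 21], we estimate the time derivatives and a modified vorticity. Put
$$
E_j^2=\int\tilde c^{-1}|\partial_t^jq|^2+(\tilde\tau H)^{-1}\partial_t^jv\cdot\partial_t^jv,\qquad Z=\operatorname{curl}\big((\bar\tau H)^{-1}v\big),
$$
$$
A=\Big|\int q\,\Big|+\sum_{j=1}^kE_j,\qquad N=A+E_0+\|Z\|_{k-1}+\|\sigma\|_k .
$$
The quantity $A$ measures the acoustic part of $W$. Clearly $N\le C|W|_k$.

**Lemma 5.2.** *For small $\varepsilon$,*
$$
|W|_k\le C(N+|F|_{k-1}),\qquad N'\le C(\varepsilon|W|_k+|F|_k), \tag{5.1}
$$
$$
A'\le C\Big(\varepsilon A+\varepsilon^{3/2}|W|_k+\varepsilon|F|_{k-1}+\|F_1\|_0+\sum_{j=1}^k\|\partial_t^jF\|_0\Big). \tag{5.2}
$$
*In particular, since $\varepsilon T=T_*$, we have $N(t)\le C\big(N(t')+\int_{t'}^t|F|_k\big)$ for $t'\le t$.*

*Proof.* The terms of order zero in (3.5) have the form $\varepsilon B(\varepsilon t,x)W$, with $B$ bounded in $C^k$. Also $|\tilde u|_k\le C\varepsilon$. With $R=\varepsilon|W|_k+|F|_{k-1}$, the equations therefore give
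$$
|\partial_tq+\operatorname{div}v|_{k-1}+|\partial_tv+\bar\tau\nabla q|_{k-1}+|\partial_t\sigma|_{k-1}\le CR. \tag{5.3}
$$
By Poincaré's inequality, it follows that
$$
\|q\|_0+\|\operatorname{div}v\|_0\le C(A+R). \tag{5.4}
$$

Let $l\ge1$ and $j+l\le k$. The $H^{l-1}$ norm of $\operatorname{curl}(\bar\tau^{-1}\partial_t^jv)$ is at most $C(N+R)$. This follows from the definition of $Z$ if $j=0$, and from (5.3) if $j\ge1$. So (2.2) and (5.3) give
$$
\|\partial_t^j(q,v)\|_l\le C\big(\|\partial_t^{j+1}(q,v)\|_{l-1}+\|\partial_t^j(q,v)\|_{l-1}+N+R\big).
$$
Induction on $l$ yields $|W|_k\le C(N+R)$, which implies the first inequality in (5.1).

The basic energy identity gives $E_0'\le CR$. For $1\le j\le k$, apply $\partial_t^j$ to the first two equations. By (3.3) and (3.6), the commutators and the terms of order zero are $O(\varepsilon^{3/2}|W|_k)$ in $L^2$, with two exceptions:
$$
j\,\partial_t\bar\tau\,\nabla\partial_t^{j-1}q\qquad\text{and}\qquad\varepsilon B\,\partial_t^jW .
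$$
By (5.3), both are at most $C\varepsilon(E_j+R)$. Hence
$$
E_j'\le C\big(\varepsilon E_j+\varepsilon^{3/2}|W|_k+\varepsilon|F|_{k-1}+\|\partial_t^jF\|_0\big).
$$
Integrating the first equation over $O$ gives
$$
\Big|\frac d{dt}\int q\,\Big|\le C\big(\varepsilon\|q\|_0+\varepsilon^{3/2}|W|_k+\|F_1\|_0\big).
$$
Together with (5.4), these estimates prove (5.2).

Finally, multiply the second equation by $(\bar\tau H)^{-1}$ and take the curl. The pressure contributes only $\nabla(\tilde\tau/\bar\tau)\times\nabla q$, so
$$
\|DZ\|_{k-1}+\|D\sigma\|_k\le C\big(\varepsilon|W|_k+\|(F_2,F_3)\|_k\big). \tag{5.5}
$$
Transport estimates for the tangent field $\tilde u=O(\varepsilon)$ complete the proof of (5.1). ∎

### 5.3 Proof of Proposition 5.1

We may assume $[F]=1$. We solve $LW=F+f$ in $O$, where the control $f$ is supported in $\omega$. Let $t_0=t_*/\varepsilon$. We take $f=0$ until time $t_0-1$, so that $|W|_k\le C$ up to that time.

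**Step 1. Damping of the pressure.** Let $\tau_*=1/\varrho^0(t_*)$, and let $X$ be the field in (3.1) for this lens. There are $\kappa>0$ and a non-zero function $\chi\in C_c^\infty(\omega)$, $\chi\ge0$, such that
$$
\nabla X(\xi,\xi)-\tfrac12(X\cdot\nabla\log\tau_*)|\xi|^2+\chi|\xi|^2\ge2\kappa|\xi|^2\quad\text{on }\overline O. \tag{5.6}
$$
Let $J=[t_0,t_0+S]$. The length $S$ will depend only on $\eta$, and we assume $\varepsilon S\le1$. Constants denoted by $C$ do not depend on $S$. Take
$$
f=(-d(t)\chi q,0,0),
$$
where $d$ is a translate of a fixed cut-off that rises from $0$ to $1$ on $[t_0-1,t_0]$ and equals $1$ on $J$.

By interpolation in space, $|q|_{k-1}$ is bounded by an arbitrarily small multiple of $|W|_k$ plus a multiple of $N$. So (5.1) gives $|W|_k\le CN$ and $N'\le CN$, and hence $N(t_0)\le C$.

On $J$ the damping commutes with $\partial_t$ and has a good sign. Thus
$$
(E_j^2)'+\int\chi|\partial_t^jq|^2\le C\varepsilon N^2,\qquad0\le j\le k .
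$$
It does not enter (5.5), and $|\int q|\le CE_0$. Consequently,
$$
\sup_J|W|_k\le C,\qquad\int_J\int\chi|\partial_t^jq|^2\le C. \tag{5.7}
$$

**Step 2. The effect of the lens.** Let $1\le j\le k$ and $z=\partial_t^{j-1}q$. Divide the first equation by $\tilde c$, apply $D$, and eliminate $\operatorname{div}Dv$ by means of the second equation. Then apply $\partial_t^{j-1}$. The commutators contain at most $k$ derivatives of $W$ and carry a factor $O(\varepsilon)$. So on $J$
$$
D(\tilde c^{-1}Dz)-\operatorname{div}(\tilde\tau\nabla z)+\chi\partial_tz=O(\varepsilon)\quad\text{in }L^2(O). \tag{5.8}
$$
On $\partial O$ we have $n\cdot Dv=-v\cdot(\tilde u\cdot\nabla)n$. The second equation therefore shows that $\partial_nq$ is the trace of a function of size $O(\varepsilon)$ in $|\cdot|_k$. Hence
$$
\|\partial_nz\|_{H^{1/2}(\partial O)}\le C\varepsilon. \tag{5.9}
$$

Multiply (5.8) by $X\cdot\nabla z+(\frac12\operatorname{div}X-\kappa+\chi)z$ and integrate by parts over $J\times O$. Since $X$ is tangent, the trace of this multiplier is bounded in $H^{-1/2}(\partial O)$ by $C\|z\|_1\le C$. By (5.9), the term on $\partial O$ is then $O(\varepsilon)$ at each time. The terms at the ends of $J$ are bounded by (5.7). Also $\tilde\tau=\tau_*+O(C_S\varepsilon)$ in $C^1$. We obtain
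$$
\begin{aligned}
\int_J\int(\kappa-\chi)|\partial_tz|^2&+\tau_*\Big(\nabla X(\nabla z,\nabla z)+\big(\chi-\kappa-\tfrac12X\cdot\nabla\log\tau_*\big)|\nabla z|^2\Big)\\
&\le C+C_S\varepsilon+C\int_J\int(|z|+\chi|\partial_tz|)(|z|+|\nabla z|).
\end{aligned}
$$
By (5.3), $E_j\le C(\|\partial_tz\|_0+\|\nabla z\|_0+\varepsilon)$. So (5.6) and (5.7) give
$$
\int_JE_j^2\le C+C_S\varepsilon+C\int_J\|\partial_t^{j-1}q\|_0^2 .
$$
By induction on $j$,
$$
\int_JA^2\le C+C_S\varepsilon+C\int_J\|q\|_0^2. \tag{5.10}
$$

**Step 3. Low frequencies.** On $J$, up to an error $O(C_S\varepsilon)$ in $L^2$, the pair $(q,v)$ solves
$$
\partial_tq+\operatorname{div}v+\chi q=0,\qquad\partial_tv+\tau_*\nabla q=0,\qquad v\cdot n=0 .
$$
This system generates a contraction semigroup for the energy $\int q^2+|v|^2/\tau_*$. The pairs $(0,v)$ with $v$ tangent and divergence free are stationary. On their orthogonal complement, where $v/\tau_*$ is a gradient, the generator has compact resolvent.

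On this complement there is no imaginary eigenvalue $i\lambda$. Indeed, an eigenvector would satisfy $\chi q=0$ and $\operatorname{div}(\tau_*\nabla q)+\lambda^2q=0$. Unique continuation gives $q=0$. Then $\operatorname{div}v=0$, and so $v=0$.

By LaSalle's principle, the first component of every orbit tends to zero in $L^2$. The convergence is uniform on compact subsets of $L^2$, and in particular on bounded subsets of $H^1$. In view of (5.7) and (5.10),
$$
\frac1S\int_JA^2\le o(1)+C_S\varepsilon,
$$
where $o(1)$ tends to zero as $S\to\infty$, uniformly in $\varepsilon$, $F$ and the coefficients. Choose $S$ large and then $\varepsilon$ small. We find a time $t_1\in J$ with $A(t_1)\le\eta$.

We now redefine $d$ after $t_1$, so that it falls to $0$ on $[t_1,t_1+1]$ and remains $0$. On this interval $N'\le CN$, and (5.2), (5.4) give $A'\le C(A+\varepsilon)$. Thus
$$
N(t_1+1)\le C,\qquad A(t_1+1)\le C(\eta+\varepsilon). \tag{5.11}
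$$

**Step 4. Flushing.** Let $[t_2,t_3]=\varepsilon^{-1}I_+$. For small $\varepsilon$ we have $t_1+1<t_2<t_3<T-2$. We use no control on $[t_1+1,t_2]$, so $|W(t_2)|_k\le C$. On $[t_2,t_3]$ we have $\bar\tau=1$ and $H=I$, and $\bar u$ is a gradient.

By compactness, there is $\chi_1\in C_c^\infty(\omega)$, $\chi_1\ge0$, whose integral over $I_+$ along each trajectory of $u^0$ is at least $2$. Solve $(\partial_t+u^0\cdot\nabla)\ell=\chi_1$, with $\ell=0$ at the left end of $I_+$. Let $b$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put
$$
\beta(t,x)=b(\ell(\varepsilon t,x)),\qquad g(t,x)=b'(\ell(\varepsilon t,x))\chi_1(x).
$$
Then $\beta=1$ near $t_2$, $\beta=0$ near $t_3$, and $D\beta=\varepsilon g+O(\varepsilon^{3/2})$ in $H^k$.

Let $(w,\varsigma)$ solve
$$
Dw+(w\cdot\nabla)\bar u+\varepsilon^{-1}\varsigma\nabla\bar q=0,\qquad D\varsigma=0,\qquad(w,\varsigma)(t_2)=(v,\sigma)(t_2).
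$$
Transport estimates give $|(w,\varsigma)|_k\le C$ and $|\partial_t(w,\varsigma)|_{k-1}\le C\varepsilon$. We take
$$
f=\varepsilon g\,(0,w,\varsigma)\ \text{ on }[t_2,t_3],\qquad f=0\ \text{ for }t\ge t_3 .
$$
This control is smooth and supported in $\omega$. It satisfies $f_1=0$, $|f|_k\le C\varepsilon$ and $|\partial_tf|_{k-1}\le C\varepsilon^2$. So Lemma 5.2 and (5.11) give
$$
|W|_k\le C,\qquad A\le C(\eta+\varepsilon^{1/2})\qquad\text{on }[t_1+1,T]. \tag{5.12}
$$

The differences $v'=v-\beta w$ and $\sigma'=\sigma-\beta\varsigma$ vanish at $t_2$. We have $D\sigma'=O(\varepsilon^{3/2})$ in $H^k$, so $\|\sigma'\|_k\le C\varepsilon^{1/2}$ on $[t_2,t_3]$. It follows that
$$
Dv'+(v'\cdot\nabla)\bar u+\tilde\tau\nabla q=O(\varepsilon^{3/2})\quad\text{in }H^k. \tag{5.13}
$$
Let $\zeta=\operatorname{curl}v'$. Since $\bar u$ is a gradient,
$$
(\bar u\cdot\nabla)v'+(v'\cdot\nabla)\bar u=\zeta\times\bar u+\nabla(\bar u\cdot v').
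$$
Applying $\operatorname{curl}$ and $\Pi$ to (5.13) and using (3.6), we get
$$
\|D\zeta\|_{k-1}+\|\partial_t\Pi v'\|_0\le C\varepsilon\|\zeta\|_{k-1}+C\varepsilon^{3/2}.
$$
Therefore $\|\zeta\|_{k-1}+\|\Pi v'\|_0\le C\varepsilon^{1/2}$ on $[t_2,t_3]$.

At time $t_3$ we have $v'=v$, $\sigma'=\sigma$ and $\zeta=Z$. By (5.4), at that time also
$$
\|q\|_0+\|v-\Pi v\|_0\le C(A+\varepsilon).
$$
With (5.12), this gives $N(t_3)\le C(\eta+\varepsilon^{1/2})$. There is no source after $t_3$, so Lemma 5.2 yields $|W|_k\le C(\eta+\varepsilon^{1/2})$ on $[t_3,T]$. Taking $\varepsilon\le\eta^2$ completes the proof. ∎

## References

[1] A. Agrachev, A. Sarychev. Controllability of 2D Euler and Navier–Stokes equations by degenerate forcing. *Comm. Math. Phys.* 265 (2006).

[2] C. Bardos, G. Lebeau, J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. *SIAM J. Control Optim.* 30 (1992).

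[3] J.-M. Coron. On the controllability of 2-D incompressible perfect fluids. *J. Math. Pures Appl.* 75 (1996).

[4] J.-M. Coron, O. Glass, Z. Wang. Exact boundary controllability for 1-D quasilinear hyperbolic systems with a vanishing characteristic speed. *SIAM J. Control Optim.* 48 (2009).

[5] J.-M. Coron, E. Trélat. Global steady-state controllability of one-dimensional semilinear heat equations. *SIAM J. Control Optim.* 43 (2004).

[6] J. J. Duistermaat, L. Hörmander. Fourier integral operators II. *Acta Math.* 128 (1972).

[7] Y. Eliashberg, N. Mishachev. *Introduction to the h-Principle.* American Mathematical Society, 2002.

[8] S. Ervedoza, O. Glass, S. Guerrero. Local exact controllability for the two- and three-dimensional compressible Navier–Stokes equations. *Comm. Partial Differential Equations* 41 (2016).

[9] A. V. Fursikov, O. Yu. Imanuvilov. *Controllability of Evolution Equations.* Seoul National University, 1996.

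[10] O. Glass. Exact boundary controllability of 3-D Euler equation. *ESAIM Control Optim. Calc. Var.* 5 (2000).

[11] O. Glass. On the controllability of the 1-D isentropic Euler equation. *J. Eur. Math. Soc.* 9 (2007).

[12] O. Glass. On the controllability of the non-isentropic 1-D Euler equation. *J. Differential Equations* 257 (2014).

[13] O. Glass, T. Horsin. Prescribing the motion of a set of particles in a three-dimensional perfect fluid. *SIAM J. Control Optim.* 50 (2012).

[14] T. Li, B. Rao. Exact boundary controllability for quasi-linear hyperbolic systems. *SIAM J. Control Optim.* 41 (2003).

[15] G. Métivier, S. Schochet. The incompressible limit of the non-isentropic Euler equations. *Arch. Ration. Mech. Anal.* 158 (2001).

[16] N. Molina. Local exact boundary controllability for the compressible Navier–Stokes equations. *SIAM J. Control Optim.* 57 (2019).

[17] M. Munk, R. Prim. On the multiplicity of steady gas flows having the same streamline pattern. *Proc. Nat. Acad. Sci. USA* 33 (1947).

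[18] H. Nersisyan. Controllability of the 3D compressible Euler system. *Comm. Partial Differential Equations* 36 (2011); arXiv:0911.1446.

[19] J. Rauch. Symmetric positive systems with boundary characteristic of constant multiplicity. *Trans. Amer. Math. Soc.* 291 (1985).

[20] D. L. Russell. Controllability and stabilizability theory for linear partial differential equations: recent progress and open questions. *SIAM Rev.* 20 (1978).

[21] S. Schochet. The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit. *Comm. Math. Phys.* 104 (1986).

[22] P. Secchi. The initial-boundary value problem for linear symmetric hyperbolic systems with characteristic boundary of constant multiplicity. *Differential Integral Equations* 9 (1996).

[23] A. Shirikyan. Euler equations are not exactly controllable by a finite-dimensional external force. *Physica D* 237 (2008).

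[24] Q. Tao. Local exact boundary controllability for the full compressible magnetohydrodynamic equations. arXiv:2611.11105 (2026).

[25] P.-F. Yao. On the observability inequalities for exact controllability of wave equations with variable coefficients. *SIAM J. Control Optim.* 37 (1999).
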